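\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\newcommand{\mR}{\mathbb{R}}
\newcommand{\mS}{\mathbb{S}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\mG}{\mathbb{G}}
\newcommand{\mH}{\mathbb{H}}
\newcommand{\mT}{\mathbb{T}}
\newcommand{\tN}{\widetilde N}
\newcommand{\tM}{\widetilde M}
\newcommand{\tY}{\widetilde Y}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Erel}{E_{\mathrm{rel}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}

\title{Weak density of smooth maps in $H^1$:\\ the classification of three-dimensional targets}
\author{Claude}
\date{Autonomous unpublished manuscript}

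\begin{document}

\maketitle

\begin{abstract}
Let $N$ be a closed three-manifold and let $m \ge 3$. We prove that smooth maps fail to be sequentially weakly dense in $H^1(B^m,N)$ exactly when $\pi_2(N) \neq 0$ and $\pi_1(N)$ has a subgroup of the form $\mZ^2 \rtimes \mZ$. For targets of any dimension, density holds if the fundamental group is hyperbolic or has virtual cohomological dimension at most two. For targets of dimension four or more, the question is algorithmically undecidable.
\end{abstract}

\medskip
{\tt AMS classification:} 58D15, 46E35, 57K30, 20F65.

{\tt Keywords:} Sobolev maps, topological singularities, relaxed energy, three-manifolds.

\section{Introduction}

The degree of a continuous map $g : \mS^d \to \mS^d$ is controlled by the pairs of points at which $g$ has a gap. Sharpening an inequality of Bourgain, Brezis and Nguyen \cite{BBN}, Nguyen \cite{Ng17} proved for $d \ge 2$ that
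\begin{equation}\label{degree}
|\deg g| \le C \iint_{|g(x)-g(y)|>\delta} \frac{\delta^d}{|x-y|^{2d}} \, dx \, dy \qquad (0<\delta<1).
\end{equation}
Dou and Jin \cite{DJ} have since settled the case $d=1$. With this power of $\delta$ the integral is dominated by a Sobolev energy: by \cite{Ng06}, for $p>1$, $u \in W^{1,p}(\mR^m)$ and all $\delta>0$,
\begin{equation}\label{gap}
\iint_{|u(x)-u(y)|>\delta} \frac{\delta^p}{|x-y|^{m+p}} \, dx \, dy \le C \int |\nabla u|^p .
\end{equation}

In the variational problems behind such estimates a map has many topological singularities, and one wants to bound the cost of removing all of them (see \cite{BCL,BBM}). For the Dirichlet energy $E(u)=\int |\nabla u|^2$ the question is as follows. Fix $m \ge 3$, let $Q=[0,1]^m$, and let $N \subset \mR^\nu$ be a closed connected smooth manifold. The relaxed energy \cite{BBC} of $u \in H^1(Q,N)$ is
$$
\Erel(u) = \inf \Big\{ \liminf_{n \to \infty} E(u_n) ; \ u_n \in C^\infty(Q,N), \ u_n \to u \mbox{ in } L^2 \Big\}.
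$$
We say that $N$ has the \emph{weak density property} if $\Erel(u)<\infty$ for all $u$, that is, if smooth maps are sequentially weakly dense in $H^1(Q,N)$. Lipschitz maps may be used instead of smooth ones, so the cube may be replaced by a ball.

The sphere $\mS^2$ has this property \cite{B90}, thanks to the bound on minimal connections in \cite{BCL}. It was conjectured that every $N$ has it (\cite{B91}, \cite[Conjecture 7.1]{HL2}). The following results are due to Haj\l asz \cite{Haj} and to Detaille and Van Schaftingen \cite{DVS}, respectively.

\begin{theorem}\label{known}
Every simply connected $N$ has the weak density property. The connected sum $\mT^3 \# \mT^3$ does not.
\end{theorem}

The property also holds when $\pi_2(N)=0$ \cite{B91}, and for certain non simply connected targets treated by Pakzad and Rivi\`ere \cite{PR}. The first counterexample, for the exponent $3$ instead of $2$, was found by Bethuel \cite{B20}. Individual weak limits are studied through their singularities in \cite{HR,CO}. These works do not decide which targets have the property. The difficulty is that $\pi_2(N)$ need not be finitely generated when $\pi_1(N)$ is infinite, so that infinitely many degrees must be controlled at once. To our knowledge, the answer was not known even for a connected sum of two hyperbolic three-manifolds.

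Our main result gives the answer for all targets of dimension three.

\begin{theorem}\label{main}
Let $N$ be a closed connected three-manifold. The weak density property fails if and only if $\pi_2(N) \ne 0$ and $\pi_1(N)$ has a subgroup isomorphic to a semidirect product $\mZ^2 \rtimes \mZ$. In all other cases, $\Erel(u) \le C E(u)$ for all $u \in H^1(Q,N)$, with $C=C(m,N)$.
\end{theorem}

Among orientable manifolds, the exceptions are thus the nontrivial connected sums with a summand modelled on one of the geometries $\mR^3$, Nil or Sol.

Theorem~\ref{main} rests on two criteria that hold in every dimension. Let $\tN$ be the universal cover of $N$, let $G=\pi_2(\tN)$, and identify $\Gamma=\pi_1(N)$ with an orbit in $\tN$. For $a \in G$, let $\|a\|$ be the infimum of the energies of the Lipschitz maps $\mS^2 \to \tN$ in the class $a$. Join the pairs of points of $\Gamma$ by paths and fill the triples by discs, equivariantly. Each quadruple then spans a sphere. This defines a cocycle $\Gamma^4 \to G$, whose class $k(N) \in H^3(\Gamma;G)$ is the first Postnikov invariant of $N$ \cite{EM}.

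All our cochains are normalized, that is, they vanish when two consecutive arguments coincide. We say that a class in $H^3(\Gamma;G)$ has \emph{growth of order $\theta \ge 0$} if it has representatives $c_y$, indexed measurably by a probability space, such that
\begin{equation}\label{growth}
\int \|c_y(x)\| \, dy \le C (1+\diam x)^\theta \quad \mbox{ for all } x \in \Gamma^4 .
\end{equation}

\begin{theorem}\label{positive}
If $k(N)$ has growth of order $\theta<2$, then $\Erel(u) \le C E(u)$ for all $u \in H^1(Q,N)$, with $C=C(m,N)$.
\end{theorem}

\begin{corollary}\label{groups}
If $\pi_1(N)$ is Gromov hyperbolic, or has a subgroup of finite index and cohomological dimension at most two, then $N$ has the weak density property.
\end{corollary}

The condition $\theta<2$ is optimal, since $k(\mT^3 \# \mT^3)$ has growth of order $2$. In the other direction we prove the following.

\begin{theorem}\label{negative}
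Let $M$ be a triangulated closed manifold modelled on $\mR^3$, {\rm Nil} or {\rm Sol}, and let $X$ be the $2$-skeleton of its universal cover. Assume that there are Lipschitz maps $i : X \to \tN$ and $r : \tN \to X$ such that $r \circ i$ is at bounded distance from the identity. Then $N$ does not have the weak density property.
\end{theorem}

The flat case is close to \cite{DVS}, where a periodic map with singularities at the points of $\mZ^3$ is used. Lattices in Nil and Sol contain no copy of $\mZ^3$, and we use a different construction, which covers the three geometries together. The two criteria also show that Theorem~\ref{main} has no effective analogue in higher dimensions.

\begin{corollary}\label{undecidable}
For $n \ge 4$, no algorithm decides whether a closed smooth $n$-manifold, given by a triangulation, has the weak density property.
\end{corollary}

Theorems~\ref{positive} and~\ref{negative} are proved, with their corollaries, in Sections~\ref{sec-pos} and~\ref{sec-neg}. Theorem~\ref{main} is proved in Section~\ref{sec-main}. We use the following facts on liftings \cite{BC}: every $u \in H^1(Q,N)$ has an $H^1$ lifting to $\tN$, and this lifting is unique up to a deck transformation. In particular, the bound $\Erel \le CE$ passes from a finite cover of $N$ to $N$.

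\section{Proof of Theorem~\ref{positive}}\label{sec-pos}

As in the proofs of \eqref{degree} in \cite{BBN,Ng17}, topology is charged to the places and scales at which the map has a gap. We measure gaps in $\tN$, where they can be large. By \eqref{growth} a gap of size $t$ costs $t^\theta$, and by a discrete form of \eqref{gap} the weighted number of such gaps is at most $Ct^{-2}E(u)$. The singularities are then removed by inserting bubbles, following \cite{BCL,B90,PR}.

We recall some standard properties of $\|\cdot\|$. It is $\Gamma$-invariant, symmetric and subadditive, and $\inf_{a \ne 0}\|a\|>0$. Since points have zero capacity in the plane, a sphere of class $a$ can be grafted onto any Lipschitz map from a triangle to $\tN$, without changing the boundary values, at an extra energy of at most $2\|a\|$.

A $k$-cochain on a set $V$ is a normalized map $V^{k+1} \to G$, and $\partial^*$ denotes the coboundary. If $\Gamma$ acts freely on $V$, the equivariant cochains compute $H^*(\Gamma;G)$. For a $3$-cocycle $c$ on $\tN$ and maps $f,f' : V \to \tN$, the formula
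$$
\cP(f,f')c\,(x_0,x_1,x_2) = \sum_{l=0}^2 (-1)^l c\big(f(x_0),\dots,f(x_l),f'(x_l),\dots,f'(x_2)\big)
$$
defines a $2$-cochain on $V$, and the usual prism identity reads
\begin{equation}\label{prism}
\partial^* \cP(f,f')c = f'^*c - f^*c .
\end{equation}

Fix a small $\delta=\delta(N)>0$. A tuple of points of $\tN$ is \emph{small} if its diameter is less than $\delta$, and \emph{large} otherwise. A small tuple $x$ spans a simplex $s(x)$ in $\tN$ with Lipschitz constant at most $C \diam x$: take the affine simplex in $\mR^\nu$, project it to $N$, and lift it. For a large pair, let $s(x)$ be a minimizing geodesic. For a large triple, let $s(x)$ be a Lipschitz triangle filling the three edges already chosen, degenerate if two consecutive points coincide. We make these choices equivariantly, with Lipschitz constants bounded in terms of $\diam x$. This is possible because $N$ is compact and $\tN$ is simply connected.

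For $x \in \tN^4$, let $\omega(x) \in G$ be the class of the sphere formed by its four triangles. Then $\omega$ is an equivariant cocycle that vanishes on small tuples, $\|\omega(x)\|$ is bounded in terms of $\diam x$, and the restriction of $\omega$ to $\Gamma$ represents $k(N)$.

\begin{lemma}\label{lem-cocycle}
Assume that $k(N)$ has growth of order $\theta$. Let $(x^\alpha)$ be a countable family in $\tN^4$ and let $\mu_\alpha \ge 0$. There is a $2$-cochain $e$ on $\tN$, vanishing on small triples and bounded in terms of the diameter, such that $c=\omega-\partial^* e$ satisfies
$$
\sum_\alpha \mu_\alpha \|c(x^\alpha)\| \le C \sum_{x^\alpha \ \mathrm{large}} \mu_\alpha (\diam x^\alpha)^\theta .
$$
The constant $C$ does not depend on the family or on the weights.
\end{lemma}

\begin{proof}
Let $\varrho : \tN \to \Gamma$ be an equivariant map at bounded distance from the identity. On $\Gamma$ we have $\omega=c_y+\partial^*e_y$ with $e_y$ equivariant. By \eqref{prism},
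$$
\omega=\varrho^*c_y+\partial^*e_y', \quad \mbox{ where } e_y'=\varrho^*e_y+\cP(\varrho,\mathrm{id})\omega .
$$
The triples in $\Gamma$ of bounded diameter form finitely many orbits. Hence, for each $y$, the cochain $e'_y$ is bounded in terms of the diameter. Fix $A$ such that the set of those $y$ for which $\|e_y'\| \le A$ on all small triples has positive outer measure. By \eqref{growth} and Markov's inequality, this set contains a $y$ with
$$
\sum_{x^\alpha \ \mathrm{large}} \mu_\alpha \|\varrho^*c_y(x^\alpha)\| \le C \sum_{x^\alpha \ \mathrm{large}} \mu_\alpha (\diam x^\alpha)^\theta .
$$
Let $e=e'_y$ on large triples and $e=0$ on small ones. Then $c$ vanishes on small quadruples, and $\|c\| \le \|\varrho^*c_y\|+4A$ everywhere.
\end{proof}

The next lemma is a form of the homogeneous extension used in \cite{B91,HL2}.

\begin{lemma}\label{lem-extension}
Divide $Q$ into cubes of side $\eps$, and let $S$ be the union of their $2$-faces. For $0<t<1$ there is a Lipschitz map $\Psi_t : Q \to Q$ that preserves each cube and takes its values in $S$ outside a set of measure at most $C_m t^3$. Moreover, for every Lipschitz map $v : Q \to N$,
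$$
\limsup_{t \to 0} E(v \circ \Psi_t) \le C_m \eps^{m-2} \int_S |\nabla (v|_S)|^2 .
$$
\end{lemma}

\begin{proof}
Identify a cube with $[-1,1]^m$, and let $\mu(x)$ be the third smallest of the numbers $|x_l|$. Define the $l$-th component of $\Psi_t(x)$ as the point of $[-1,1]$ closest to $x_l/\max(\mu(x),t)$. The definitions agree on common faces, and $|\nabla \Psi_t| \le C/\max(\mu,t)$.

The set $\{\mu<t\}$ has measure at most $Ct^3$, so its contribution to the energy tends to $0$. On $\{\mu \ge t\}$, consider the region where $x'=(x_1,x_2)$ are the two coordinates of least modulus, and write $x=(x',x'')$. There $\mu$ depends only on $x''$, and $\Psi_t(x)=(x'/\mu,\mathrm{sgn}\, x'') \in S$. The Jacobian $\mu^2$ of the change of variables $x'=\mu \xi$ cancels the factor $\mu^{-2}$ in the energy. The other regions are treated in the same way.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{positive}.}
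By \cite{B91} (see \cite[Theorem 1.2]{D}), the following maps are strongly dense in $H^1(Q,N)$: those that are smooth outside a finite union $\Sigma$ of $(m-3)$-dimensional planes and satisfy $|\nabla u| \le C_u/\dist(\cdot,\Sigma)$. Since $\Erel$ is lower semicontinuous in $L^2$, we may assume that $u$ is such a map, and is not constant. Constants denoted by $C$ do not depend on $u$.

\medskip
\noindent{\it Step 1: counting the gaps.} Let $\tilde u$ be a lifting of $u$, and let $g$ be the maximal function of $|\nabla u| 1_Q$. Then $\int g^2 \le CE(u)$, $g \le C_u/\dist(\cdot,\Sigma)$, and
\begin{equation}\label{pointwise}
\dist(\tilde u(x),\tilde u(x')) \le C|x-x'|\big(g(x)+g(x')\big) \quad \mbox{ for } x,x' \in Q \setminus \Sigma .
\end{equation}
The last estimate is the usual pointwise inequality for the real function $\dist(\tilde u(x),\tilde u(\cdot))$.

For $j \ge -1$ let $V_j=2^{-j}\mZ^m \cap Q$; thus $V_{-1}=\{0\}$. For $x \in V_j$ put
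$$
B_j(x)=(B(x,2^{-j}) \cap Q) \setminus \Sigma, \qquad \lambda_j(x)=2^{-j}\inf_{B_j(x)} g .
$$
Choose $x^* \in B_j(x)$ with $2^{-j}g(x^*) \le 2\lambda_j(x)$, and set $f_j(x)=\tilde u(x^*)$. Each $B_j(x)$ contains a point at distance at least $2^{-j}/C_u$ from $\Sigma$, so
\begin{equation}\label{bounded}
\lambda_j(x) \le C_u \quad \mbox{ for all } j \mbox{ and } x .
\end{equation}
For fixed $j$, the sets $B_j(x)$ have bounded overlap and measure comparable to $2^{-jm}$. Therefore
\begin{equation}\label{onescale}
2^{-j(m-2)}\sum_{x \in V_j} \lambda_j(x)^2 \le CE(u) .
\end{equation}
For the same reason, and because $\theta<2$, we have for every $t>0$
\begin{equation}\label{allscales}
\sum_{j \ge -1} 2^{-j(m-2)} \sum_{\lambda_j(x) \ge t} \lambda_j(x)^\theta
\le C\int_Q g^\theta \sum_{2^j \le g/t} 2^{j(2-\theta)} \le Ct^{\theta-2}E(u) .
\end{equation}
This use of the maximal function comes from the proof of \eqref{gap} in \cite{Ng06}.

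\medskip
\noindent{\it Step 2: connecting the singularities.} For $j \ge 0$, let $K_j$ be the standard triangulation of $Q$ with vertex set $V_j$. Its simplices are the chains $x_0<\dots<x_k$, for the coordinatewise partial order, with $x_k-x_0 \in 2^{-j}\{0,1\}^m$. Let $\phi_j(x)=2^{-j}\lfloor 2^jx \rfloor$, coordinate by coordinate. For $J \ge j \ge 0$ this is an order preserving simplicial map $K_J \to K_j$. Also $\phi_j \circ \phi_{j+1}=\phi_j$ for all $j \ge -1$.

For every $j \ge -1$ and every triangle $\tau$ of $K_{j+1}$, take the three quadruples that occur in $\cP(f_j \circ \phi_j,f_{j+1})$ at $\tau$, and give them the weight $2^{-j(m-2)}$. By \eqref{pointwise}, the diameter of such a quadruple is at most $C$ times the largest value of $\lambda_j$ or $\lambda_{j+1}$ at the vertices involved. Each vertex of each $V_j$ is involved a bounded number of times. Lemma~\ref{lem-cocycle} and \eqref{allscales}, with $t=\delta/C$, thus give $e$ and $c=\omega-\partial^*e$ such that
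\begin{equation}\label{total}
\sum_{j \ge -1} 2^{-j(m-2)} \sum_{\tau \in K_{j+1}} \|\cP(f_j \circ \phi_j,f_{j+1})c\,(\tau)\| \le CE(u) .
\end{equation}

Now let $J$ be large and $\eps=2^{-J}$. Define a $2$-cochain on $V_J$ by
$$
b=f_J^*e+\sum_{j=-1}^{J-1} \cP(f_j \circ \phi_j,f_{j+1} \circ \phi_{j+1})c .
$$
The map $f_{-1} \circ \phi_{-1}$ is constant, so \eqref{prism} gives
\begin{equation}\label{connection}
\partial^*b=f_J^*\partial^*e+f_J^*c=f_J^*\omega .
\end{equation}
The term of index $j$ vanishes on a triangle $\tau$ of $K_J$ unless $\phi_{j+1}(\tau)$ has three distinct vertices. A given triangle of $K_{j+1}$ is the image of at most $C2^{(J-j)(m-2)}$ triangles $\tau$. Indeed, the first vertex of $\tau$ lies in a prescribed cube of side $2^{-j-1}$, and at least two of its coordinates are determined, because adding $\eps$ to them changes their rounded value. Hence \eqref{total} controls the sum over $j$.

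The term $f_J^*e$ vanishes unless $f_J(\tau)$ is large. Since the series in \eqref{allscales} converges, there are $o(\eps^{2-m})$ such triangles as $J \to \infty$. On these, both $\|f_J^*e\|$ and the Lipschitz constant of $s(f_J(\tau))$ are bounded independently of $J$, by \eqref{pointwise} and \eqref{bounded}. On the other triangles we use \eqref{onescale} to bound the energy of $s(f_J(\tau))$. Altogether,
\begin{equation}\label{mass}
\limsup_{J \to \infty} \ \eps^{m-2}\sum_{\tau \in K_J} \Big( E\big(s(f_J(\tau))\big)+\|b(\tau)\| \Big) \le CE(u) .
\end{equation}

\medskip
\noindent{\it Step 3: the approximation.} Define $v$ on each triangle $\tau$ of $K_J$ by grafting a sphere of class $-b(\tau)$ onto $s(f_J(\tau))$; nothing is grafted if $b(\tau)=0$. By \eqref{connection}, the obstruction cocycle of $v$ vanishes, so $v$ extends to the $3$-skeleton. Since $Q$ is contractible, the $2$-skeleton is contractible inside the $3$-skeleton. Thus $v$ is null-homotopic on the $2$-skeleton, and it extends from there to a Lipschitz map $Q \to \tN$.

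Project this map to $N$ and apply Lemma~\ref{lem-extension}, with $t \le \eps$ small enough. By \eqref{mass}, we obtain Lipschitz maps $u_J : Q \to N$ with $\limsup E(u_J) \le CE(u)$.

It remains to check that $u_J \to u$ in measure. Since $\inf_{a \ne 0}\|a\|>0$, estimate \eqref{mass} shows that the cubes containing a triangle with $b(\tau) \ne 0$ have total measure $O(\eps^2)$. On the other cubes, $u_J-u=O(\eps)$ locally uniformly in $Q \setminus \Sigma$, outside the exceptional set of Lemma~\ref{lem-extension}. \qed

\medskip
\noindent{\bf Proof of Corollary~\ref{groups}.}
If $\Gamma$ is hyperbolic, then $\tN$ satisfies a linear isoperimetric inequality. In the definition of $k(N)$ we may therefore use geodesics, and discs of area at most $C\diam x$. By uniformization, $\|a\|$ is at most twice the area of any Lipschitz sphere in the class $a$. So $k(N)$ has growth of order $1$. In the second case we pass to a finite cover, for which $H^3(\Gamma;G)=0$. \qed

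\medskip
The same argument gives growth of order $2$ when $\Gamma$ satisfies a quadratic isoperimetric inequality, as $\mZ^3 * \mZ^3$ does.

\section{Proof of Theorem~\ref{negative}}\label{sec-neg}

The three model spaces are the Lie groups $\mG=\mR^2 \rtimes \mR$, with product and left invariant metric
$$
(p,z)\cdot(p',z')=(p+e^{zB}p',z+z'), \qquad |e^{-zB}dp|^2+dz^2 .
$$
Here $B=0$ for $\mR^3$, $B=\left(\begin{smallmatrix} 0&1\\0&0 \end{smallmatrix}\right)$ for Nil, and $B=\left(\begin{smallmatrix} 1&0\\0&-1 \end{smallmatrix}\right)$ for Sol. We call $z$ the height. Since $B$ has trace zero, the closed form $\sigma=dp_1 \wedge dp_2$ is left invariant and has norm one.

A Lipschitz map with values in $X$ has rank at most two almost everywhere. The main point is that approximation by such maps is expensive.

\begin{proposition}\label{prop-rank}
Let $A,R_0 \ge 1$. There is a nonconstant Lipschitz map $v : [0,1]^3 \to \mG$ with the following property. If $w_n : [0,1]^3 \to \mG$ are Lipschitz maps of rank at most two a.e., if $w_n \to w$ a.e., and if $\dist(w,v) \le R_0$ a.e., then
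$$
\liminf_{n \to \infty} E(w_n) \ge A\,E(v) .
$$
\end{proposition}

As in \cite{B20,DVS}, the lower bound is a sum of equal contributions from many scales. We start from a conformal parametrization of a horizontal plane. At each scale we move part of the plane to distant heights, at almost no cost in energy. A map of rank two cannot follow this motion, and it must spend a fixed amount of energy at a distance from $v$ that depends on the scale.

Write $x=(x',x_3) \in \mR^2 \times \mR$. A map on a cube of side $l$, parallel to the axes, is \emph{standard of size $S$} if it has the form $x \mapsto g \cdot (Sx'/l,0)$ with $g \in \mG$. Its energy is $2S^2l$. For $h \ge 1$, fix a smooth function $\psi_h : \mR \to [0,1]$ with $\psi_h(0)=0$, $\psi_h(z)=1$ for $|z| \ge h$, and $|\psi_h'| \le 2/h$.

\begin{lemma}\label{lem-block}
Let $S',h \ge 1$ and $0<\eps<1$. There are $S \ge 1$ and a Lipschitz map $\beta : [0,S]^3 \to \mG$, with height $Z$, such that:
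\begin{enumerate}
\item[(a)] $\beta(x)=(x',0)$ near the boundary, and $E(\beta) \le (1+\eps)2S^3$;
\item[(b)] $\beta$ is standard of size $S'$ on each of finitely many nonoverlapping subcubes, whose total energy is at least $(1-\eps)2S^3$;
\item[(c)] $\int \psi_h(Z)\, d\varphi \wedge \beta^*\sigma \ge S^3/30$ for some $1$-Lipschitz function $\varphi$ that vanishes on the boundary.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eta>0$ be small. Take a $1$-periodic Lipschitz function $\zeta : \mR \to [-h,h]$ that, in each period, equals $h$ on one interval and $-h$ on another, these intervals having total length at least $1-\eta$. By adjusting their lengths, we arrange that $\int_0^1\zeta=0$ for Nil, and that $\int_0^1e^{2\zeta}=1$ for Sol. For large $D$, define $(P,Z_0) : \mR^2 \to \mG$ by
$$
\begin{array}{lll}
Z_0=h, & P=(x_1,x_2) & \mbox{for } \mR^3,\\[3pt]
Z_0=\zeta(x_2/D), & P=\big(x_1+\int_0^{x_2}\zeta(s/D)\,ds,\ x_2\big) & \mbox{for Nil},\\[3pt]
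Z_0=\zeta(x_1/D), & P=\big(\int_0^{x_1}e^{2\zeta(s/D)}\,ds,\ x_2\big) & \mbox{for Sol}.
\end{array}
$$
In each case $P(x')-x'$ is periodic, and $\det \nabla P$ is positive with mean one. The energy density is
$$
2\det\nabla P+|\nabla Z_0|^2 .
$$
On each strip where $Z_0=\pm h$, the map has the form $g \cdot (\lambda x',0)$. Here $\lambda=e^{\pm h}$ for Sol, and $\lambda=1$ otherwise.

Choose $\eta$ small and then $D$ large. The mean of $|\nabla Z_0|^2$ is then as small as we wish. Moreover the strips contain nonoverlapping squares of side $S'/\lambda$ that carry a proportion of $\det\nabla P$ as close to one as we wish.

Let $q_0=[S/3,2S/3]^3$ and $\chi=(1-\dist(\cdot,q_0))_+$. Put
$$
\beta(x)=\big(x'+\chi(x)(P(x')-x'),\ \chi(x)Z_0(x')\big).
$$
The Lipschitz constant of $\beta$ is bounded independently of $S$, and the layer $\{0<\chi<1\}$ has volume $O(S^2)$. Hence (a) and (b) hold for large $S$. For (c), take a $1$-Lipschitz function $\varphi$ that vanishes on the boundary and equals $x_3-S/2$ on $q_0$. Since $\psi_h(0)=0$, the integral in (c) equals
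$$
\int_{q_0}\psi_h(Z_0)\det\nabla P+O(S^2).
$$
This exceeds $S^3/30$ for large $S$, because $|q_0|=S^3/27$ and $\psi_h(Z_0)=1$ on the strips.
\end{proof}

\begin{lemma}\label{lem-form}
For every compact set in $\mG$ there is a smooth, compactly supported $1$-form $\xi$ such that $\Omega=d\xi$ equals $\sigma$ on that set and satisfies $|\Omega| \le C$ on $\mG$. The constant $C$ is absolute.
\end{lemma}

\begin{proof}
Fix $\Phi_1 \in C_c^\infty(\mR^2)$ equal to $p_1p_2$ on the unit disc, and $\vartheta \in C_c^\infty(\mR)$ equal to $1$ on $[-1,1]$. For large $l$, let $\Phi(p)=l^2\Phi_1(p/l)$ and
$$
\Omega=d\big(\vartheta(z/l)\,\partial_2\Phi\,dp_2\big).
$$
For Sol, use $-d(\vartheta(z/l)\,\partial_1\Phi\,dp_1)$ instead on $\{z<0\}$. Both expressions equal $\partial_1\partial_2\Phi\,\sigma$ for $|z| \le l$, so $\Omega$ is smooth and closed. We have $|dp_2| \le 1$ where the first expression is used, and $|dp_1| \le 1$ where the second is used. Since $|\nabla\Phi| \le Cl$, it follows that $|\Omega| \le C$. Finally, a closed compactly supported $2$-form on $\mR^3$ has a compactly supported primitive.
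\end{proof}

\noindent{\bf Proof of Proposition~\ref{prop-rank}.}
In this proof $C$ is an absolute constant. We first record a homotopy formula. Let $f,f'$ be bounded $H^1$ maps into $\mG$ with $\dist(f,f') \le R$, and let $\Omega$ be a smooth, bounded, closed $2$-form. Then
\begin{equation}\label{homotopy}
f'^*\Omega-f^*\Omega=d\kappa, \qquad |\kappa| \le L(R)\|\Omega\|_\infty\big(|\nabla f|+|\nabla f'|\big),
\end{equation}
where $L(R)$ depends only on $R$. Indeed, use the homotopy $F_t(f,f')$, where $F_t(a,b)=a \cdot (t(a^{-1}b))$ and multiplication by $t \in [0,1]$ is taken in the coordinates $(p,z)$. The map $F$ commutes with left translations, so its derivatives are bounded on $\{\dist(a,b) \le R\}$.

\medskip
\noindent{\it Step 1: construction of $v$.} Let $K$ be a large integer, $\eps=1/(2K)$ and $S_0=1$. For $k=1,\dots,K$ in turn, put
$$
h_k=K\max\big(R_{k-1},L(R_{k-1})\big),
$$
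and let $S_k$ and $\beta_k$ be given by Lemma~\ref{lem-block} with $S'=S_{k-1}$ and $h=h_k$. Let $\Omega_k=d\xi_k$ be given by Lemma~\ref{lem-form} for a compact set containing $[0,S_k]^2 \times \{0\}$ and the image of $\beta_k$. Set
$$
R_k=R_{k-1}+\diam \supp\Omega_k .
$$

We insert these blocks in the opposite order. By scaling, we may work on $[0,S_K]^3$. Let $\cQ_K$ consist of this cube alone, let $v_{K+1}(x)=(x',0)$, and let $E_0=E(v_{K+1})$. Suppose that $v_{k+1}$ is standard of size $S_k$ on each cube of a family $\cQ_k$. On each of these cubes, replace it by the rescaled and left translated copy of $\beta_k$ with the same boundary values. Call the new map $v_k$, and let $\cQ_{k-1}$ be the family of all the subcubes provided by (b). Finally set $v=v_1$.

By (a), $E(v_k) \le (1+\eps)^KE_0 \le 2E_0$. By (b), the energy of $v_{k+1}$ on the cubes of $\cQ_k$ is at least $(1-\eps)^KE_0 \ge E_0/2$. Also $\dist(v_k,v_{k+1}) \le R_k-R_{k-1}$, so that
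\begin{equation}\label{close}
\dist(w,v_k) \le R_{k-1} .
\end{equation}

\medskip
\noindent{\it Step 2: one cube.} We may assume that $E(w_n)$ tends to a finite limit $E_\infty$. Then $w \in H^1$ and $E(w) \le E_\infty$. Fix $q \in \cQ_k$. After a left translation and a change of scale, $q=[0,S_k]^3$ and $v_k=\beta_k$; all the integrals below scale like the energy. With $\psi=\psi_{h_k}$, and with $Z$ and $\varphi$ as in Lemma~\ref{lem-block}, put
$$
T_q(f)=\int_q\psi(Z)\,d\varphi\wedge f^*\Omega_k=\int_q d(\psi(Z))\wedge d\varphi\wedge f^*\xi_k .
$$
By (c),
\begin{equation}\label{T1}
T_q(v_k) \ge \frac1{60}\int_q|\nabla v_{k+1}|^2 .
\end{equation}
We have $|\nabla(\psi(Z))| \le 2|\nabla v_k|/h_k$. Thus \eqref{homotopy}, \eqref{close}, an integration by parts and the choice of $h_k$ give
\begin{equation}\label{T2}
|T_q(w)-T_q(v_k)| \le \frac CK\int_q\big(|\nabla w|^2+|\nabla v_k|^2\big).
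\end{equation}
Since $\xi_k$ has compact support, $w_n^*\xi_k$ converges weakly in $L^2$ to $w^*\xi_k$. Hence
\begin{equation}\label{T3}
T_q(w_n) \to T_q(w).
\end{equation}

We now use the rank condition. It implies that the pull-back by $w_n$ of \emph{every} smooth $2$-form is closed. Apply this to $\psi(z)\Omega_k$, and let $z_n$ be the height of $w_n$. Since $\varphi$ vanishes on $\partial q$, we obtain
$$
T_q(w_n)=\int_q\big(\psi(Z)-\psi(z_n)\big)\,d\varphi\wedge w_n^*\Omega_k .
$$
Let $D_n=\dist(w_n,w)$. Where $D_n>R_k$, the point $w_n$ lies outside $\supp\Omega_k$, by \eqref{close}. Where $D_n \le R_{k-1}$, we have $|\psi(Z)-\psi(z_n)| \le 4R_{k-1}/h_k \le 4/K$. Therefore
\begin{equation}\label{T4}
|T_q(w_n)| \le C\int_q\Big(\frac1K+1_{\{R_{k-1}<D_n \le R_k\}}\Big)|\nabla w_n|^2 .
\end{equation}

\medskip
\noindent{\it Step 3: summation.} The sets $\{R_{k-1}<D_n \le R_k\}$, $1 \le k \le K$, are disjoint. Summing \eqref{T1}--\eqref{T4} over $q \in \cQ_k$ and over $k$, we find
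$$
\frac{K}{120}E_0 \le C(E_\infty+E_0).
$$
Since $E(v) \le 2E_0$, the conclusion follows for $K$ large. \qed

\medskip
\noindent{\bf Proof of Theorem~\ref{negative}.}
By the uniform boundedness principle of Hang and Lin (\cite[Theorem 9.6]{HL3}, see also \cite{MVS}), the weak density property implies that $\Erel(u) \le CE(u)$ for all $u \in H^1(Q,N)$. We show that no such bound holds. It suffices to treat $m=3$. For larger $m$ one takes maps that depend on three variables only, and applies Fubini's theorem and Fatou's lemma.

Identify $\tM$ with $\mG$, and let $v : Q \to \mG$ be Lipschitz. In each $3$-simplex, project radially onto the boundary from a point of the central part of the simplex, and call the resulting map $\rho$. The function $|x|^{-2}$ is locally integrable in $\mR^3$. So, averaging over the centers as in \cite{HaL}, we can choose them such that $\rho \circ v \in H^1(Q,X)$ and $E(\rho \circ v) \le CE(v)$. Let $\tilde u=i \circ \rho \circ v$, and let $u$ be its projection to $N$. Then
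$$
E(u) \le CE(v), \qquad \dist(r \circ \tilde u,v) \le R_0,
$$
with $C$ and $R_0 \ge 1$ independent of $v$. Take for $v$ the map of Proposition~\ref{prop-rank}, for this $R_0$ and a large $A$.

Let $u_n$ be smooth maps with bounded energy that converge to $u$ in $L^2$. By the Poincar\'e inequality, they have liftings $\tilde u_n$ whose mean distance to a fixed point of $\tN$ is bounded. A subsequence converges a.e.\ to an $H^1$ lifting of $u$. After a deck transformation, this lifting is $\tilde u$. The maps $w_n=r \circ \tilde u_n$ are Lipschitz with values in $X$, so Proposition~\ref{prop-rank} applies to them. It follows that $\Erel(u) \ge A\,E(v)/C$. Since $A$ is arbitrary and $E(v)>0$, the bound $\Erel \le CE$ fails. \qed

\medskip
\noindent{\bf Proof of Corollary~\ref{undecidable}.}
We follow Markov's method. By the Adian--Rabin theorem \cite{Rab}, triviality of a finitely presented group $\Lambda$ is undecidable. Replacing $\Lambda$ by $\Lambda*\Lambda$, we may assume that it is trivial or infinite. Let $Y$ be a presentation $2$-complex of $\Gamma=\mZ^2\times\Lambda$. Thicken it to an $(n+1)$-dimensional handlebody, and let $N$ be the boundary. This construction is effective. Since $n \ge 4$, the natural map $N \to Y$ induces an isomorphism of fundamental groups.

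If $\Lambda$ is trivial, $N$ has the weak density property by Corollary~\ref{groups}. If $\Lambda$ is infinite, it contains a geodesic line, which is a Lipschitz retract of $\Lambda$. Hence there are Lipschitz maps $\mZ^3\to\Gamma\to\mZ^3$ whose composition is the identity. Let $X$ be as in Theorem~\ref{negative} with $M=\mT^3$. Both $X$ and $\tN$ are simply connected and have compact quotients. So these maps extend, cell by cell, to Lipschitz maps $X\to\tN$ and $\tY\to X$. Composing the second with $\tN\to\tY$, we see that Theorem~\ref{negative} applies. Thus $N$ has the weak density property if and only if $\Lambda$ is trivial. \qed

\section{Proof of Theorem~\ref{main}}\label{sec-main}

We use the prime decomposition and the geometrization theorem, for which we refer to \cite{AFW}. A closed orientable prime three-manifold is aspherical unless its fundamental group is finite or $\mZ$. A closed aspherical three-manifold has a virtually solvable fundamental group if and only if it is modelled on $\mR^3$, Nil or Sol. In that case it is finitely covered by a torus bundle over the circle.

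Every other closed orientable aspherical three-manifold $M$ can be cut along a possibly empty family of incompressible tori so that some piece $Y$ is either hyperbolic of finite volume or Seifert fibered over a hyperbolic orbifold. In the Seifert case the class $f$ of a regular fiber is undistorted: for $x_* \in \tM$ there is $L$ such that
\begin{equation}\label{undistorted}
|k| \le L\dist(x_*,f^kx_*) \quad \mbox{ for all } k \in \mZ .
\end{equation}
If $Y=M$, this is a classical property of the geometries $\mH^2\times\mR$ and $\widetilde{\mathrm{SL}}_2$. Otherwise $f$ lies in the group of a boundary torus. These groups are undistorted by the theorem of Kapovich and Leeb \cite{KL}, which provides a bi-Lipschitz map, preserving the decomposition, from $\tM$ onto the universal cover of a nonpositively curved manifold.

The next two lemmas use the straight simplices of Gromov and Thurston \cite{G}, and projections onto the vertex spaces of a tree as in \cite{BBF}.

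\begin{lemma}\label{lem-three}
Let $M$ be a closed orientable aspherical three-manifold that is not modelled on $\mR^3$, {\rm Nil} or {\rm Sol}, and let $\Lambda=\pi_1(M)$. Then a generator of $H^3(\Lambda;\mZ\Lambda)\cong\mZ$ has growth of order $1$, for the $\ell^1$ norm on $\mZ\Lambda$.
\end{lemma}

\begin{proof}
The lifts of the tori are planes that cut $\tM$ into blocks, and the dual graph is a tree. Let $\tY$ be a block over $Y$ and let $H$ be its stabilizer. Put $n=3$ and $F=\{1\}$ if $Y$ is hyperbolic. Put $n=2$ and $F=\langle f\rangle$ if $Y$ is Seifert fibered.

The group $H/F$ is a lattice of isometries of $\mH^n$. There is an $H$-equivariant map $\pi$ from $\tY$ onto the complement in $\mH^n$ of a family of disjoint horoballs, one for each boundary plane. For $n=3$ it is a diffeomorphism. For $n=2$ it is a fibration by lines invariant under $f$. Extend $\pi$ to $\tM$ by sending each component of $\tM\setminus\tY$ to the ideal center of the corresponding horoball. Fix a small closed ball $D$ in the interior of $\pi(\tY)$ whose translates under $H/F$ are disjoint. Our probability space is $D$ with its normalized volume.

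Let $V \subset \tM$ be the vertex set of the lift of a fine triangulation of $M$, with no vertex on the tori. For $y\in D$ and $x\in V^{n+1}$, consider the geodesic simplex with vertices $\pi(x_0),\dots,\pi(x_n)$. Let $a_y(x)=\pm1$, according to its orientation, if $y$ is in its interior, and let $a_y(x)=0$ otherwise. These simplices are affine in the Klein model, so $a_y$ is a cocycle for almost every $y$. We claim that
\begin{equation}\label{volume}
\int_D\sum_{\gamma\in F\backslash\Lambda}|a_y(\gamma x)|\,dy\le C \quad \mbox{ for all } x\in V^{n+1}.
\end{equation}
Indeed, each coset $H\gamma$ contributes at most the volume of one geodesic simplex divided by that of $D$, and this is bounded. It contributes nothing unless $\pi(\gamma x_0)$, $\pi(\gamma x_1)$, $\pi(\gamma x_2)$ are distinct. In that case no two of $x_0,x_1,x_2$ lie in the same component of the complement of $\gamma^{-1}\tY$. This block is then the median, in the dual tree, of the blocks containing $x_0,x_1,x_2$. So at most one coset contributes, which proves \eqref{volume}.

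If $n=3$, set $b_y=a_y$. If $n=2$, let
$$
h(x)=\inf_{k\in\mZ}\big(k+L\dist(x,f^kx_*)\big).
$$
By \eqref{undistorted}, $h$ is finite. It is $L$-Lipschitz on $\tM$ and satisfies $h(fx)=h(x)+1$. Define $b_y$ as the cup product
$$
b_y(x_0,x_1,x_2,x_3)=a_y(x_0,x_1,x_2)\big(1_{\{h>0\}}(x_3)-1_{\{h>0\}}(x_2)\big).
$$
The first factor is $F$-invariant. The moduli of the second factor at the $F$-translates of $x$ add up to at most $1+L\dist(x_2,x_3)$. In both cases \eqref{volume} gives
$$
\int_D\sum_{\gamma\in\Lambda}|b_y(\gamma x)|\,dy\le C(1+\diam x).
$$
Hence, for almost every $y$, the formula $c_y(x)=\sum_\gamma b_y(\gamma^{-1}x)\gamma$ defines an equivariant cocycle on $V$ with values in $\mZ\Lambda$. Its restriction to an orbit satisfies \eqref{growth} with $\theta=1$.

It remains to identify the class of $c_y$. Under the isomorphisms $H^3(\Lambda;\mZ\Lambda)\cong H^3_c(\tM;\mZ)\cong\mZ$, this class is the value of $b_y$ on the locally finite fundamental cycle of the triangulation of $\tM$. If a simplex has a vertex outside $\tY$, the associated geodesic simplex lies in a slightly enlarged horoball, and so misses $D$. On the other simplices, straightening gives a map uniformly close to $\pi$.

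For $n=3$, the value is therefore the local degree of $\pi$ at $y$. For $n=2$, the cocycle $a_y$ is Poincar\'e dual to the line $\pi^{-1}(y)$, within a tube around this line on which $h$ is proper. The value is then the increment of $1_{\{h>0\}}$ along the line. In both cases it equals $\pm1$, with a sign that does not depend on $y$.
\end{proof}

\begin{lemma}\label{lem-free}
Let $\Gamma=\Gamma_1*\dots*\Gamma_l$. A class in $H^3(\Gamma;G)$ has growth of order $1$ if its restriction to each $\Gamma_j$ does.
\end{lemma}

\begin{proof}
Use the word metric associated with a union of finite generating sets of the factors. Let $\pi_j:\Gamma\to\Gamma_j$ send a reduced word to its first syllable if that syllable belongs to $\Gamma_j$, and to $1$ otherwise. This map is $\Gamma_j$-equivariant. Moreover,
\begin{equation}\label{syllables}
\sum_j\sum_{\gamma\in\Gamma/\Gamma_j}\dist\big(\pi_j(\gamma^{-1}x),\pi_j(\gamma^{-1}x')\big)\le\dist(x,x'),
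\end{equation}
because for neighbors $x,x'$ exactly one term is nonzero, and it equals $1$.

Let $c^j_y$ be representatives of the restrictions as in \eqref{growth}, indexed by the product of the probability spaces. They vanish on constant tuples, so $\int\|c^j_y(x)\|\,dy\le C\diam x$. Set
$$
c_y(x)=\sum_j\sum_{\gamma\in\Gamma/\Gamma_j}\gamma\, c_y^j\big(\pi_j(\gamma^{-1}x)\big) \quad \mbox{ for } x \in \Gamma^4 .
$$
By \eqref{syllables}, the sum is finite and $\int\|c_y(x)\|\,dy\le C\diam x$. The equivariant cocycle $c_y$ restricts to $c_y^j$ on $\Gamma_j$. Since restriction identifies $H^3(\Gamma;G)$ with $\bigoplus_jH^3(\Gamma_j;G)$, it represents the given class.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{main}.}
A subgroup of finite index in a group $\mZ^2\rtimes\mZ$ has the same form, so the condition in the theorem is unchanged by finite covers. The bound $\Erel\le CE$ descends from finite covers, and the hypothesis of Theorem~\ref{negative} involves only $\tN$. We may therefore assume that $N$ is orientable. Let $N=M_1\#\dots\#M_l$ be its prime decomposition, so that $\Gamma$ is the free product of the groups $\Gamma_j=\pi_1(M_j)$.

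\medskip
\noindent{\it The cases of density.} If $G=0$, then $k(N)=0$ and Theorem~\ref{positive} applies. Suppose now that $\Gamma$ has no subgroup $\mZ^2\rtimes\mZ$. We claim that every class in $H^3(\Gamma_j;G)$ has growth of order $1$. This is clear if $\Gamma_j$ is finite or $\mZ$. Otherwise $M_j$ satisfies the assumptions of Lemma~\ref{lem-three}. By Poincar\'e duality, $H^3(\Gamma_j;G)\cong H_0(\Gamma_j;G)$, naturally in $G$. Hence every class is the image of the generator of $H^3(\Gamma_j;\mZ\Gamma_j)$ under a homomorphism $\mZ\Gamma_j\to G$, $\gamma\mapsto\gamma a$, for some $a\in G$. Since $\|\sum n_\gamma\gamma a\|\le\|a\|\sum|n_\gamma|$, the claim follows. By Lemma~\ref{lem-free}, $k(N)$ has growth of order $1$, and Theorem~\ref{positive} gives $\Erel\le CE$.

\medskip
\noindent{\it The cases of failure.} Suppose that $G\ne0$ and that $\Gamma$ has a subgroup $\mZ^2\rtimes\mZ$. By the Kurosh theorem, this subgroup is conjugate into some $\Gamma_j$, and $M=M_j$ is then aspherical. The subgroup has nonzero third homology modulo $2$, so the corresponding cover of $M$ is compact. Hence $\pi_1(M)$ is virtually solvable, and $M$ is modelled on $\mR^3$, Nil or Sol. Write $N=M\#M'$. Since $G\ne0$, the manifold $M'$ is not simply connected.

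Triangulate $M$. Let $M^\circ$ be $M$ minus the open ball used for the connected sum, which we take inside a $3$-simplex. The manifold $\tN$ contains a copy $\tM^\circ$ of the preimage of $M^\circ$ in $\tM$, and $X\subset\tM^\circ$. Let $i$ be this inclusion.

Each boundary sphere $S$ of $\tM^\circ$ bounds a submanifold $W$ of $\tN$ on its other side. Since $M'$ is not simply connected, $W$ contains another copy of $\tM^\circ$, and so is not compact. Hence there is a geodesic ray in $W$ that starts on $S$ and realizes the distance to $S$. As $\tN$ has bounded geometry, this ray has a tubular neighborhood of uniform width, which we trivialize by a parallel frame. Collapsing the complement of the tube gives a Lipschitz map $W\to\mS^2$ that has degree $\pm1$ on $S$. After a homotopy in a collar of $S$, we obtain a Lipschitz retraction $W\to S$. We transport it to the other boundary spheres by $\pi_1(M)$, which permutes them simply transitively. This gives a Lipschitz retraction $\tN\to\tM^\circ$.

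Finally, $M^\circ$ collapses onto a subcomplex of the $2$-skeleton of $M$. Lifting this collapse gives a Lipschitz map $\tM^\circ\to X$ at bounded distance from the inclusion. The composition $r:\tN\to X$ satisfies the hypothesis of Theorem~\ref{negative}, so the weak density property fails. \qed

\begin{thebibliography}{99}

\bibitem{AFW} M. Aschenbrenner, S. Friedl, H. Wilton, \emph{3-manifold groups}, European Mathematical Society, Z\"urich, 2015.

\bibitem{B90} F. Bethuel, A characterization of maps in $H^1(B^3,S^2)$ which can be approximated by smooth maps, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 7 (1990), 269--286.

\bibitem{B91} F. Bethuel, The approximation problem for Sobolev maps between two manifolds, Acta Math. 167 (1991), 153--206.

\bibitem{B20} F. Bethuel, A counterexample to the weak density of smooth maps between manifolds in Sobolev spaces, Invent. Math. 219 (2020), 507--651.

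\bibitem{BBC} F. Bethuel, H. Brezis, J.-M. Coron, Relaxed energies for harmonic maps, in \emph{Variational methods}, Birkh\"auser, Boston, 1990, 37--52.

\bibitem{BC} F. Bethuel, D. Chiron, Some questions related to the lifting problem in Sobolev spaces, Contemp. Math. 446 (2007), 125--152.

\bibitem{BBM} J. Bourgain, H. Brezis, P. Mironescu, Lifting, degree, and distributional Jacobian revisited, Comm. Pure Appl. Math. 58 (2005), 529--551.

\bibitem{BBN} J. Bourgain, H. Brezis, H.-M. Nguyen, A new estimate for the topological degree, C. R. Math. Acad. Sci. Paris 340 (2005), 787--791.

\bibitem{BCL} H. Brezis, J.-M. Coron, E. H. Lieb, Harmonic maps with defects, Comm. Math. Phys. 107 (1986), 649--705.

\bibitem{BBF} M. Bucher, M. Burger, R. Frigerio, A. Iozzi, C. Pagliantini, M. B. Pozzetti, Isometric embeddings in bounded cohomology, J. Topol. Anal. 6 (2014), 1--25.

\bibitem{CO} G. Canevari, G. Orlandi, Topological point singularities of manifold-valued maps and approximability by smooth maps, arXiv:2605.28622.

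\bibitem{D} A. Detaille, A complete answer to the strong density problem in Sobolev spaces with values into compact manifolds, arXiv:2305.12589.

\bibitem{DVS} A. Detaille, J. Van Schaftingen, Analytical obstructions to the weak approximation of Sobolev mappings into manifolds, arXiv:2412.12889.

\bibitem{DJ} X. Dou, Z. Jin, Degenerate constants in degree inequalities for Sobolev circle maps: on some problems posed by Brezis, arXiv:2605.24626.

\bibitem{EM} S. Eilenberg, S. MacLane, Homology of spaces with operators. II, Trans. Amer. Math. Soc. 65 (1949), 49--99.

\bibitem{G} M. Gromov, Volume and bounded cohomology, Publ. Math. Inst. Hautes \'Etudes Sci. 56 (1982), 5--99.

\bibitem{Haj} P. Haj\l asz, Approximation of Sobolev mappings, Nonlinear Anal. 22 (1994), 1579--1591.

\bibitem{HL2} F. Hang, F.-H. Lin, Topology of Sobolev mappings. II, Acta Math. 191 (2003), 55--107.

\bibitem{HL3} F. Hang, F.-H. Lin, Topology of Sobolev mappings. III, Comm. Pure Appl. Math. 56 (2003), 1383--1415.

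\bibitem{HaL} R. Hardt, F.-H. Lin, Mappings minimizing the $L^p$ norm of the gradient, Comm. Pure Appl. Math. 40 (1987), 555--588.

\bibitem{HR} R. Hardt, T. Rivi\`ere, Connecting rational homotopy type singularities, Acta Math. 200 (2008), 15--83.

\bibitem{KL} M. Kapovich, B. Leeb, 3-manifold groups and nonpositive curvature, Geom. Funct. Anal. 8 (1998), 841--852.

\bibitem{MVS} A. Monteil, J. Van Schaftingen, Uniform boundedness principles for Sobolev maps into manifolds, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 36 (2019), 417--449.

\bibitem{Ng06} H.-M. Nguyen, Some new characterizations of Sobolev spaces, J. Funct. Anal. 237 (2006), 689--720.

\bibitem{Ng17} H.-M. Nguyen, A refined estimate for the topological degree, C. R. Math. Acad. Sci. Paris 355 (2017), 1046--1049.

\bibitem{PR} M. R. Pakzad, T. Rivi\`ere, Weak density of smooth maps for the Dirichlet energy between manifolds, Geom. Funct. Anal. 13 (2003), 223--257.

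\bibitem{Rab} M. O. Rabin, Recursive unsolvability of group theoretic problems, Ann. of Math. 67 (1958), 172--194.

\end{thebibliography}

\end{document}
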